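# Approximations of Isomorphism and Logics with Group-Theoretic Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Polynomial-time isomorphism tests draw on three main techniques: Weisfeiler–Leman refinement, linear algebra, and Luks's group-theoretic method. The first two are known to be insufficient, both for deciding graph isomorphism and for capturing PTIME by a logic. We show that adding the third does not suffice.

We define an infinitary $k$-variable logic $\mathrm{LG}^k$. It contains the linear-algebraic logic of Dawar, Grädel and Pakusa over all primes, and its analogue over the rings $\mathbb Z/m$. It also has quantifiers that count string isomorphisms in generated groups of odd order or with bounded composition factors, quantifiers for fibrewise isomorphism, and quantifiers for all constraint problems with a Mal'tsev polymorphism. For every $k$ we construct non-isomorphic graphs that agree on $\mathrm{LG}^k$. It follows that fixed-point logic with counting, rank and Luks's algorithm for these groups does not capture PTIME.

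The proof has two main parts. The Signalizer Functor Theorem gives a non-abelian counterpart of the argument from Maschke's Theorem used for linear operators. Constraints over arbitrary groups are handled by showing that a Mal'tsev operation cannot refute the pigeonhole principle for linear maps.

## 1. Introduction

Graph isomorphism can be decided in quasi-polynomial time [1], and no polynomial-time algorithm is known. One way to locate the difficulty is to study hierarchies of polynomial-time tests and ask whether some fixed level decides the problem.

For the Weisfeiler–Leman hierarchy the answer is negative, by the construction of Cai, Fürer and Immerman [4]. Their graphs encode linear equations, which led to the invertible-map equivalences of Dawar and Holm [9]. Dawar, Grädel and Pakusa [7] matched these equivalences with an infinitary logic $\mathrm{LA}^k$ that has all linear-algebraic operators over finite fields. They proved that no level decides isomorphism if one characteristic is left out. Building on Lichter's work [17], Dawar, Grädel and Lichter [6] removed that restriction. Ó Conghaile [20] proposed a test based on linear algebra over the integers, and Gkantzounis [11] recently showed that it also fails at every level.

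These questions are tied to the search for a logic capturing PTIME. The results above rule out fixed-point logic with counting (FPC) and rank logic. Choiceless polynomial time has now been separated from PTIME as well [21], and so has its extension by rank and witnessed symmetric choice [25].

None of these results addresses Luks's method [18]. It solves the *string isomorphism problem*: given a permutation group $H$ and two structures on its domain, find the elements of $H$ that map one structure to the other. The running time is polynomial if $H$ is solvable or belongs to the class $\Gamma_d$ of groups whose composition factors embed in $\mathrm{Sym}(d)$. Group-theoretic operators for logics were suggested in [5], and Dahan [10] showed that an operator for the order of a group defines Lichter's query. To our knowledge, no lower bound was known for a logic with string isomorphism. The usual constructions are of little use here, because they reduce isomorphism to a coset problem in a solvable group. Dawar and Hella [8] noted a similar obstacle for another family of quantifiers, those closed under partial Mal'tsev operations.

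Our main result, Theorem 7.1, is a lower bound for all three techniques together. We define a logic $\mathrm{LG}^k$ in which linear-algebraic and group-theoretic quantifiers can be nested freely. For every $k$ there are non-isomorphic structures that it does not distinguish. Consequently, no extension of FPC by such operators captures PTIME.

Groups may be presented in two ways. A group given by *generators* must have odd order or bounded prime divisors, which covers $\Gamma_d$ and all $p$-groups. For *coset constraints* of bounded arity, the groups are arbitrary. The two presentations need different arguments.

For generated groups we use an idea of Gkantzounis [11], who encoded the sign of a permutation in characteristics 2 and 3, following the use of two characteristics by Berkholz and Grohe [2]. We replace 3 by a large prime $q$. The difference between our two structures can then be moved into characteristic 2 or $q$, whichever does not divide the order of the group at hand. For linear operators, the principle that such a coprime twist is invisible is due to [7], where it rests on Maschke's Theorem. We prove it for permutation groups by the Signalizer Functor Theorem.

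For constraints over arbitrary groups, no coprime characteristic is available. We therefore spread the twist over the points of a vector space, as a Boolean function that is defined only modulo polynomials of low degree. We then turn a solution for one such function into a solution for any other, using only the identities of the operation $xy^{-1}z$.

## 2. Preliminaries

Structures are finite and relational, and $[n]=\{1,\dots,n\}$. We write $\mathbb Z_p$ for the $p$-adic integers. A $p'$-group is a finite group of order prime to $p$.

**Counting logic.** $\mathrm C^k$ is infinitary logic with counting quantifiers and $k$ variables. Its equivalence is characterised by the bijective $k$-pebble game [14].

**Interpretations and quantifiers.** A *tagged interpretation* $I$ has a dimension $\ell\ge1$ and a finite set $J$ of tags. In a structure $\mathfrak A$ with parameters $\bar a$, it defines a subset of $A^\ell\times J$, some relations on this subset, and a binary relation $\approx$. An $s$-ary relation is given by one formula in $s\ell$ variables for each $s$-tuple of tags. If $\approx$ is a congruence, then $I(\mathfrak A,\bar a)$ is the quotient. The Lindström quantifier of a class $\mathcal K$ asserts that $I(\mathfrak A,\bar a)$ is defined and lies in $\mathcal K$.

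In a $k$-variable formula we have $|\bar a|\le k$ and $s\ell\le k$. The number of tags is not restricted, so tags can replace the number sort of FPC.

A $\mathrm C^k$-formula about $I(\mathfrak A,\bar a)$ translates into a counting formula in the defining relations, with $(k+1)\ell$ variables besides the parameters. Congruence classes are counted by sorting tuples according to the size of their class; see [23].

**Coprime action.** Let an elementary abelian $p$-group $N$ act on a $p'$-group $H$. We use two classical facts [16, 24]:

$$H=\langle C_H(N_0) : |N:N_0|\le p\rangle, \tag{1}$$

$$|H:C_H(N)|=\prod_{|N:N_0|=p}|C_H(N_0):C_H(N)|. \tag{2}$$

The next theorem is due to Glauberman [12] for solvable values and to McBride [19] in general. The general case uses the classification of finite simple groups.

**Theorem 2.1 (Signalizer Functor Theorem).** *Let an elementary abelian $p$-group $P$ of rank at least 3 act on a finite group $G$. For each $x\in P\setminus\{1\}$ let $\Theta(x)$ be a $P$-invariant $p'$-subgroup of $C_G(x)$. Suppose that $\Theta(x)\cap C_G(y)\le\Theta(y)$ for all $x,y\ne1$. Then the groups $\Theta(x)$ generate a $p'$-group $W$, and $C_W(x)=\Theta(x)$ for all $x\neq1$.*

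## 3. A Logic with Linear-Algebraic and Group-Theoretic Operators

A *Mal'tsev operation* is a ternary operation with $\mu(x,y,y)=\mu(y,y,x)=x$. An example is $xy^{-1}z$ in a group. It preserves every coset of a subgroup of a power of that group.

Call a structure *$d$-tame* if, in every structure $\mathrm C^d$-equivalent to it, all non-abelian composition factors of the automorphism group have order at most $d!$. So counting logic must certify that the group is of the kind Luks's method handles. For $d\ge3$, rooted connected graphs of degree at most $d$ are $d$-tame [18]. So are tournaments, whose automorphism groups have odd order.

**Definition 3.1.** $\mathrm{LG}^k$ is the extension of $\mathrm C^k$ by the following quantifiers, applied to tagged interpretations. The total number of variables is at most $k$, and $d$ ranges over the numbers up to $k$.

- **(L) Linear algebra.** Any class of tuples of square 0-1 matrices that does not separate two tuples which are simultaneously similar over $\mathbb Z_p$ for every prime $p$.
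- **(G) Generated groups.** The input is a set $X$ with two tuples of relations $\bar R,\bar R'$ and a ternary relation listing permutations $g_y$ of $X$, for $y$ in a subset $Y\subseteq X$. Let $H=\langle g_y:y\in Y\rangle$. For a threshold $\nu\ge1$, the quantifier asserts that $|H|$ is odd or has no prime divisor above $d$, and that at least $\nu$ elements of $H$ map $\bar R$ to $\bar R'$.
- **(F) Fibrewise isomorphism.** The input is a set $X$ with relations $\bar R,\bar R'$ and an equivalence relation, whose classes we call fibres. The quantifier asserts that $\bar R$ induces a $d$-tame structure on each fibre, and that some permutation fixing each fibre setwise maps $\bar R$ to $\bar R'$.
- **(M) Mal'tsev constraints.** For any finite structure $\mathfrak T$ whose relations are preserved by a Mal'tsev operation, the class of structures with a homomorphism to $\mathfrak T$.

Similarity over all $\mathbb Z_p$ implies similarity over every field and every ring $\mathbb Z/m$. Thus (L) contains the quantifiers of $\mathrm{LA}^k$ for all primes. It also contains solvability of linear systems over $\mathbb Z/m$ and over $\mathbb Z$.

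The quantifiers (G) can be evaluated in polynomial time by Luks's algorithm. For the groups in question they express membership, order, the order of a set stabiliser, and coset intersection.

The fibres in (F) need not be ordered. If they are rooted connected graphs of bounded degree, then Luks's algorithm evaluates (F) in polynomial time too. Taking a single fibre, with a copy of a fixed graph on the tags, one can state the isomorphism type of a component of bounded degree. Hence, for every degree bound, a fixed $\mathrm{LG}^k$ identifies all graphs that obey it.

Each problem in (M) is tractable [3]. The templates have unrestricted size, so (M) covers coset constraints over a group that grows with the input.

## 4. The Structures and Their Symmetries

Fix $k\ge3$, and put $K=(k+6)^2$ and $h=K+1$. Choose the following numbers as small as possible:

- a prime $q>k$;
- a multiple $n$ of $q-1$ with $n>2K+q^{qK}$;
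- a number $j$ with $2^j\ge4k(j+2)$.

Put $\rho=j+2$ and $r=2^j$, so that $r\ge4k\rho$. Let $D=[n]$ and $V=\mathbb F_2^m$. The dimension $m>r$ will be chosen in Section 7.

### 4.1. Two encodings of the sign

Consider the graph whose vertices are the 2-subsets of $D$, the points of $D$, and one further vertex $*$. Each 2-subset is joined to its two points, and each point is joined to $*$. Let $M_2$ be its vertex-edge incidence matrix over $\mathbb F_2$. The graph is connected, so the sum of coordinates identifies $\operatorname{coker}M_2$ with $\mathbb F_2$. As in [11], this matrix will be used to count inversions.

For the second encoding let $W=(\mathbb F_q^{\,q-1})^{\otimes D}$, with basis $[q-1]^D$. For distinct $e,e'\in[q-1]$, let $E_{ee'}$ send a basis word to the sum of all words obtained by changing one letter $e'$ to $e$. Let $M_q$ be the 0-1 matrix of the map $\bigoplus_{e\ne e'}W\to W$ with components $E_{ee'}$. The group $\mathrm{Sym}(D)$ permutes its rows and columns.

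Split $D$ into blocks of size $q-1$. Let $\beta\in W$ be the tensor product, over the blocks, of the vector $\sum_{\pi\in \mathrm{Sym}(q-1)}\operatorname{sgn}(\pi)\,\pi(1)\otimes\dots\otimes\pi(q-1)$. The next lemma extends the corresponding fact for $q=3$ in [11].

**Lemma 4.1.** *The class $[\beta]\in\operatorname{coker}M_q$ is non-zero, and $g[\beta]=\operatorname{sgn}(g)[\beta]$ for all $g\in\mathrm{Sym}(D)$.*

*Proof.* Every $E_{ee'}$ annihilates $\beta$, and the transpose of $E_{ee'}$ is $E_{e'e}$. So $\beta$ is orthogonal to $\operatorname{im}M_q$. As $\langle\beta,\beta\rangle$ is a power of $(q-1)!$, we get $[\beta]\ne0$.

Let $\tau$ be a transposition. The vector $\xi=\beta+\tau\beta$ is annihilated by all $E_{ee'}$. It lies in $Q\otimes W'$, where $Q$ is the symmetric square of the two exchanged factors and $W'$ is the product of the others. Let $\varphi$ be a linear form vanishing on $\operatorname{im}M_q$. Then $\varphi$ and $\xi$ define maps $Q\to W'^*$ and $W'^*\to Q$ that commute with the $E_{ee'}$, and $\varphi(\xi)$ is the trace of their composite.

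View $Q$ as the space of quadratic forms, on which $E_{ee'}$ acts as $X_e\,\partial/\partial X_{e'}$. The form $X_1^2$ generates $Q$ and spans the common kernel of the $E_{1e}$. So the composite is a scalar. Its trace is zero, because $q$ divides $\dim Q=q(q-1)/2$. Hence $\xi\in\operatorname{im}M_q$. ∎

### 4.2. A system defining polynomials of low degree

The following homogeneous system over $\mathbb F_2$ is called the *gadget*. For each binary word $\omega$ of length at most $j$, it has variables $F_\omega(\bar v,x)$ with $\bar v\in V^{|\omega|}$ and $x\in V$. For $|\omega|<j$ its equations are

$$F_\omega(\bar v,x)=F_{\omega0}(\bar v,x,x),\qquad F_{\omega0}(\bar v,x,x')=F_{\omega1}(\bar v,x',x).$$

For $|\omega|=j$ and linearly independent $x,x'$ they are

$$F_\omega(\bar v,0)+F_\omega(\bar v,x)+F_\omega(\bar v,x')+F_\omega(\bar v,x+x')=0.$$

Write $y(x)$ for the variable that belongs to the empty word. Each variable and each equation is indexed by at most $\rho$ vectors, while the degree in the next lemma is exponential in $\rho$.

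**Lemma 4.2.** *A function $y:V\to\mathbb F_2$ extends to a solution of the gadget if and only if it is a polynomial of degree at most $r$.*

*Proof.* In a solution, $F_\omega(\bar v,\cdot)$ has degree at most $2^{j-|\omega|}$. This is clear for $|\omega|=j$. For the induction step, if $F_{\omega0}(\bar v,\cdot,\cdot)$ has degree at most $e$ in each of its two arguments, then its diagonal has degree at most $2e$.

Conversely, by linearity it suffices to extend a product of $r$ affine functions. If $F_\omega(\bar v,\cdot)$ is a product of $2^{j-|\omega|}$ affine functions, split it into halves $P$ and $P'$. Put $F_{\omega0}(\bar v,x,x')=F_{\omega1}(\bar v,x',x)=P(x)P'(x')$ and continue recursively. ∎

### 4.3. The construction

Take $h$ copies of the gadget, with variables $y_c(x)$ for $c\in[h]$. For every $v\in V$ and $p\in\{2,q\}$ take new vectors of variables over $\mathbb F_p$. These are $x_c$, indexed by the columns of $M_p$, and $z_{cc'}$, indexed by its rows, where $c,c'\in[h]$. The *$p$-equations at $v$* are the rows of

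$$M_p\,x_c+\sum_{c'}z_{cc'}=b_c\quad(c\in[h]),\qquad\qquad\sum_c z_{cc'}=b^{c'}\quad(c'\in[h]). \tag{3}$$

For $p=2$ we add two kinds of terms to the left-hand sides of the first family. For every $c$, we add $y_c(v)$ to row $*$. For $c=1$ and every 2-subset $P\subseteq D$, we add a new variable $t_P$ to row $P$.

We write $b$ for the family of all right-hand sides, over all $v$ and $p$. The *$p$-load* of $b$ at $v$ is the class of $\sum_cb_c-\sum_{c'}b^{c'}$ in $\operatorname{coker}M_p$.

All our structures are induced substructures of one structure $\mathfrak U$. Its elements are:

- the tuples in $V^\rho$ and the pairs in $V\times D$;
- the pairs consisting of a variable and a value for it;
- the pairs consisting of an equation and an assignment to its variables. For a gadget equation the assignment must satisfy it. For an equation in (3) it is arbitrary.

The *place* of an element is the tuple of vectors that indexes it, padded with zeros to length $\rho$. The *support* $\operatorname{supp}\bar u$ of a tuple of elements is the span of all vectors in their places. Its dimension is at most $\rho|\bar u|$.

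The relations of $\mathfrak U$ are unary and binary:

- the maps $V^\rho\to V^\rho$ given by $\rho\times\rho$ matrices, and the map sending an element to its place;
- unary predicates recording the kind of an element and all its indices that involve neither $V$ nor $D$;
- relations between the elements at $v$ and the set $\{v\}\times D$, recording the indices that involve $D$;
- the relation "add 1" on the values of each variable;
- the relation joining an assignment to each of the values it assigns;
- a relation joining, at $v$, the value 0 of $t_P$ to $(v,\min P)$ and the value 1 to $(v,\max P)$.

Let $\mathfrak A_b\subseteq\mathfrak U$ be obtained by deleting the assignments that violate their equation in (3).

Let $\mathcal G\le\operatorname{Aut}(\mathfrak U)$ be generated by three kinds of maps.

1. A map $\gamma\in\mathrm{GL}(V)$ acts on places.
2. For $v\in V$ and $g\in\mathrm{Sym}(D)$, the map $g_v$ applies $g$ to the indices at $v$. It also adds 1 to the value of $t_{gP}$ whenever $g$ reverses the order of $P$.
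3. A *shift* adds a fixed vector to the values of the variables, and hence to the assignments. This vector must vanish on the $t_P$ and solve the gadget equations. An *inner $p$-shift* changes only variables $x_c$ and $z_{cc'}$ over $\mathbb F_p$.

Each $\theta\in\mathcal G$ maps $\mathfrak A_b$ onto a structure of the same form, which we denote by $\mathfrak A_{\theta b}$.

Call $b$ *admissible* if its $q$-load at every $v$ is $(-1)^{\varepsilon_v}[\beta]$ for some $\varepsilon_v\in\mathbb F_2$. In that case put

$$f_b(v)=\varepsilon_v+(\text{the 2-load of $b$ at }v).$$

An odd $g_v$ changes both summands at $v$, by Lemma 4.1 and by counting inversions. So the maps $g_v$ and the inner shifts leave $f_b$ unchanged. A general shift adds $\sum_cy_c$ to $f_b$, and $\gamma$ replaces $f_b$ by $f_b\circ\gamma^{-1}$.

For $f:V\to\mathbb F_2$ let $\mathfrak A_f$ be the structure with the following right-hand sides at $v$. For $p=q$ take $b_1=\beta$. For $p=2$ put $f(v)$ in row $*$ of $b_1$. All other entries are zero. This $b$ is admissible and $f_b=f$. Moreover $\gamma\mathfrak A_f=\mathfrak A_{f\circ\gamma^{-1}}$.

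**Lemma 4.3.** *If $\mathfrak A_f\cong\mathfrak A_g$, then $\sum_vf(v)=\sum_vg(v)$.*

*Proof.* An isomorphism acts on $V^\rho$ by an element of $\mathrm{GL}(V)$, and it induces a permutation of $D$ for each $v$. After composing it with maps of the first two kinds, we may assume that it fixes all indices. It then translates the values of each variable, fixes those of the $t_P$, and acts accordingly on assignments. So it is a shift. By Lemma 4.2, $g$ differs from some $f\circ\gamma^{-1}$ by a polynomial of degree at most $r<m$. The values of such a polynomial sum to zero. ∎

### 4.4. Homogeneity

Part (b) of the next lemma is the pigeonhole argument of [11].

**Lemma 4.4.** *Let $\bar u$ be a tuple of at most $K$ elements of $\mathfrak U$, and let $v\in V$.*

*(a) Let $\delta$ be a family of right-hand sides for the $p$-equations at $v$. Suppose that it has load zero and vanishes at every equation that has an assignment in $\bar u$. Then some inner $p$-shift at $v$ fixes $\bar u$ and adds $\delta$ to the right-hand sides.*

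*(b) There is a transposition $\tau$ such that $\tau_v$ fixes $\bar u$.*

*Proof.* (a) Since $h>K$, there are a first index $c_0$ and a second index $c_0'$ that do not index any entry of $\bar u$. Choose $x_{c_0}$ with $M_px_{c_0}=\sum\delta_c-\sum\delta^{c'}$. Put

$$z_{cc_0'}=\delta_c\ \ (c\ne c_0),\qquad z_{c_0c'}=\delta^{c'}\ \ (c'\ne c_0'),\qquad z_{c_0c_0'}=\delta^{c_0'}-\sum_{c\ne c_0}\delta_c,$$

and let all other entries be zero. This shift adds $\delta$. It vanishes on every variable that receives a value in $\bar u$.

(b) Discard the points of $D$ that occur in the index of an entry of $\bar u$, other than an entry over $\mathbb F_q$. There are at most $2K$ of them. Each entry gives a remaining point $i$ one of at most $q^q$ labels. The label consists of the letter at position $i$ of the indexing word, if there is one, and the values assigned to those variables of the equation that correspond to $i$. Two remaining points receive the same labels from all entries. Their transposition fixes $\bar u$. In particular, it reverses no 2-subset that indexes an entry. ∎

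**Lemma 4.5.** *Let $b$ be admissible and let $\bar u$ be a tuple of at most $K$ elements of $\mathfrak A_b$.*

*(a) Suppose that $b'$ is admissible, that $\bar u$ also lies in $\mathfrak A_{b'}$, and that $p\in\{2,q\}$. Then there is $\theta\in\mathcal G$ such that $\theta b$ and $b'$ differ only in $p$-equations.*

*(b) Suppose that $\bar u$ also lies in $\mathfrak A_f$, and that $U\supseteq\operatorname{supp}\bar u$ is a subspace of dimension at most $r$. Then there is $\theta\in\mathcal G$ such that $\theta\mathfrak A_b=\mathfrak A_g$ for some $g$ with $g|_U=f|_U$.*

*In both cases $\theta$ fixes $\bar u$ and preserves the place of every element.*

*Proof.* (a) Let $\tilde p$ be the other prime. At each $v$, apply the map from Lemma 4.4(b) if this is needed to make the $\tilde p$-loads equal. The right-hand sides agree at the equations of $\bar u$, because $\bar u$ lies in both structures. So Lemma 4.4(a) makes all $\tilde p$-equations agree.

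(b) Some polynomial of degree at most $r$ equals $f-f_b$ on $U$. Extend it to a solution of the gadget, and use this as a shift on a copy $c_0$ that does not index any entry of $\bar u$. Afterwards $g=f_b$ agrees with $f$ on $U$, so $\bar u$ lies in $\mathfrak A_g$. Use the proof of (a) to make the $q$-equations agree with those of $\mathfrak A_g$. This does not change $f_b$, so the 2-loads now agree as well. Finish with Lemma 4.4(a). ∎

Call an interpretation *invariant* if its defining formulas are replaced by $\mathcal G$-invariant relations on $\mathfrak U$. We retain the bounds $|\bar a|\le k$ and $s\ell\le k$. An invariant interpretation can be evaluated in every $\mathfrak A_b$, and $I(\mathfrak A_b,\bar a)\cong I(\mathfrak A_{\theta b},\theta\bar a)$ for all $\theta\in\mathcal G$.

## 5. Operators of Coprime Order

### 5.1. Transport

Fix $p\in\{2,q\}$. Let $\mathfrak A=\mathfrak A_b$ and $\mathfrak A'=\mathfrak A_{b'}$ differ only in $p$-equations, and let $\bar a$ be a tuple of at most $2k$ elements lying in both. Let $N$ be the group of inner $p$-shifts that fix $\bar a$ and do not change the right-hand sides. It is an elementary abelian $p$-group and acts on both structures. We write $N_{\bar u}$ for the stabiliser of $\bar u$.

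An inner $p$-shift $s$ is *good* for a tuple $\bar u$ of $\mathfrak A$ if it fixes $\bar a$ and $s\bar u$ lies in $\mathfrak A'$.

**Lemma 5.1.** *If $|\bar a\bar u|\le K$, then a good shift for $\bar u$ exists. The difference of two good shifts acts on $\bar u$ like an element of $N$.*

*Proof.* At each $v$, alter $b'-b$ at an unused index $c_0$ so that its load becomes zero. Lemma 4.4(a), applied to $\bar a$, then gives a good shift.

Let $s$ and $s'$ be good. The change that $s-s'$ makes to the right-hand sides has load zero and vanishes at the equations of $\bar a\bar u$. By Lemma 4.4(a), some $s''$ fixing $\bar a\bar u$ makes the same change. Then $s-s'-s''\in N$. ∎

An *anchor* is a tuple $\bar o$ of $\mathfrak A$ together with its image $\bar o'$ under a good shift. Say that $\bar u$ is *matched* with $\bar u'$ if a good shift sends $\bar o\bar u$ to $\bar o'\bar u'$.

By Lemma 5.1, for tuples of length at most $K-|\bar a\bar o|$, matching is a bijection between the $N_{\bar o}$-orbits in $\mathfrak A$ and those in $\mathfrak A'$. Matched orbits have equal size. This defines a bijection $T_{\bar o}$ from the $N_{\bar o}$-invariant relations and functions on $\mathfrak A$ to those on $\mathfrak A'$. It has the following properties.

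- **(T1)** It commutes with $N$. It maps the restriction to $\mathfrak A$ of a $\mathcal G$-invariant relation, with parameters $\bar a$, to the restriction to $\mathfrak A'$.
- **(T2)** Lengthening the anchor extends the map. Replacing $\bar o'$ by another possible image composes it with an element of $N$.
- **(T3)** Matched tuples satisfy the same $\mathrm C^{K-|\bar a\bar o|}$-formulas in relations that correspond under $T_{\bar o}$.

The first two hold because shifts commute and belong to $\mathcal G$. For (T3), Duplicator keeps the pebbled tuples matched. She appends them to the anchor and plays a bijection that respects the resulting matching of orbits.

**Corollary 5.2.** *Let $b,b'$ be any admissible families. If tuples of at most $2k$ elements of $\mathfrak A_b$ and $\mathfrak A_{b'}$ lie in the same $\mathcal G$-orbit, then, taken as parameters, they satisfy the same $\mathrm C^{K-2k}$-sentences in $\mathcal G$-invariant relations.*

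*Proof.* Make the tuples equal by an element of $\mathcal G$. Then apply Lemma 4.5(a), and (T3) with the empty anchor. ∎

In particular, whether an invariant interpretation is defined, and whether it gives a well-formed input for (G) or (F), does not depend on the admissible $b$. For the rest of this section, $I$ is invariant, and $X,X'$ are the universes of $I(\mathfrak A,\bar a)$ and $I(\mathfrak A',\bar a)$.

### 5.2. Linear operators

The next statement is a version of the main technical result of [7].

**Proposition 5.3.** *The binary relations of $I(\mathfrak A,\bar a)$ and $I(\mathfrak A',\bar a)$ are simultaneously similar over $\Lambda=\mathbb Z[1/p,\zeta_p]$, where $\zeta_p$ is a primitive $p$-th root of unity.*

*Proof.* The module of $\Lambda$-valued functions on tagged $\ell$-tuples is the direct sum of its $\chi$-components, where $\chi$ ranges over the characters of $N$. The same stabilisers, and hence the same characters, occur in both structures. If $\chi$ occurs, then $N_{\bar o}\le\ker\chi$ for some $\ell$-tuple $\bar o$. All functions in the $\chi$-component are then $N_{\bar o}$-invariant. By (T1), $T_{\bar o}$ maps this component isomorphically onto its counterpart. By (T3), it commutes with the matrices of the defining relations. Take the sum of these maps over all $\chi$.

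It remains to pass to the quotient. If $E$ is the matrix of $\approx$, then $\Lambda^X=\operatorname{im}E$. The quotient of a matrix $M$ acts on it by $Eu\mapsto Mu$. So our isomorphism restricts to the required one. ∎

### 5.3. Generated groups

A permutation group does not split into components in this way. We can still transport the centralisers of subgroups of small index in $N$, and then reassemble them.

**Proposition 5.4.** *Suppose that $I$ defines inputs for (G), with groups $H\le\mathrm{Sym}(X)$ and $H'\le\mathrm{Sym}(X')$. If $H$ is a $p'$-group, then $|H'|=|H|$, and both groups contain the same number of elements mapping $\bar R$ to $\bar R'$.*

*Proof.* We use anchors of length at most $8k$ and formulas with at most $3k$ variables, so (T3) applies throughout.

*Step 1: transporting subgroups.* Identify permutations with their graphs. By (T1) and (T3), each anchor gives an $N$-equivariant group isomorphism

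$$T_{\bar o}:C_{\mathrm{Sym}(X)}(N_{\bar o})\longrightarrow C_{\mathrm{Sym}(X')}(N_{\bar o}).$$

It preserves and reflects the property of mapping $\bar R$ to $\bar R'$, and that of fixing $\bar R$.

Let $B\le\mathrm{Sym}(X)$ be $N$-invariant and centralised by some $N_{\bar o}$ with $|\bar o|\le4k$. Then $T(B)=T_{\bar o}(B)$ does not depend on the anchor. This follows from (T2) by comparing two anchors with their concatenation.

*Step 2: subgroups of index at most $p^2$.* Let $N_0\le N$ have index at most $p^2$, and put

$$N_0^*=\bigcap_{x,y\in X}N_0N_{xy}.$$

The groups $N_0$ and $N_0^*$ have the same orbits on $X^2$, so they centralise the same permutations. Since $|N:N_0|\le p^2$, two terms of the intersection suffice. Hence $N_0^*\ge N_{\bar o}$, where $\bar o$ represents at most four elements of $X$.

The group $H$ is $N$-invariant, so we can define $\Theta(N_0)=T(C_H(N_0))$. This is an $N$-invariant $p'$-group centralised by $N_0$. By equivariance,

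$$C_{\Theta(N_0)}(N_1)=\Theta(N_1)\qquad\text{whenever }N_0\le N_1. \tag{4}$$

*Step 3: completion.* We extend $\Theta$, with these properties, to all subgroups of $N$ by induction on the index. Let $P=N/N_0$ have rank at least 3. It acts on $C_{\mathrm{Sym}(X')}(N_0)$. For $x,y\in N\setminus N_0$, equation (4) gives

$$\Theta(\langle N_0,x\rangle)\cap C(y)=\Theta(\langle N_0,x,y\rangle)\le\Theta(\langle N_0,y\rangle).$$

Let $\Theta(N_0)$ be generated by the groups $\Theta(\langle N_0,x\rangle)$. By Theorem 2.1 it is a $p'$-group in which the centraliser of $x$ is $\Theta(\langle N_0,x\rangle)$. This implies (4) for $N_0$. In the end we obtain a $p'$-group $\Theta(1)\le\mathrm{Sym}(X')$ that contains every $\Theta(N_0)$.

*Step 4: the generators.* Let $\bar u'$ represent the index of a generator $g'$ of $H'$. Choose an anchor $\bar u$ with image $\bar u'$. Then $\bar u$ represents the index of a generator $g\in C_H(N_{\bar u})$, and $T_{\bar u}(g)=g'$. Apply (1) to the action of $N/N_{\bar u}$ on $C_H(N_{\bar u})$. It shows that $g$ is a product of elements of groups $C_H(N_0)$ with $N_0\ge N_{\bar u}$ and $|N:N_0|\le p$. Therefore $g'\in\Theta(1)$.

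So $H'\le\Theta(1)$ is a $p'$-group. By (4), $C_{H'}(N_0)\le T(C_H(N_0))$ whenever $|N:N_0|\le p$. We may now exchange the roles of the two structures, which gives

$$C_{H'}(N_0)=T(C_H(N_0))\qquad\text{whenever }|N:N_0|\le p. \tag{5}$$

*Step 5: counting.* By (2) and (5), $|H|=|H'|$. Equation (5) also holds for the stabilisers of $\bar R$ in $H$ and $H'$, so these have equal order too.

The elements of $H$ mapping $\bar R$ to $\bar R'$ form an $N$-invariant set, which is empty or a coset of the stabiliser. In the second case its size is prime to $p$, so it contains a fixed point of $N$. By (5), the image of this fixed point lies in $H'$, and it maps $\bar R$ to $\bar R'$. The converse is symmetric. ∎

## 6. Constraints over Arbitrary Groups

### 6.1. Mal'tsev sections

A *combination* of elements of a set $X$ is an element of the free Mal'tsev algebra on $X$. If $\mathsf t$ is a combination and $\varphi$ maps $X$ into a Mal'tsev algebra, then $\mathsf t[x\mapsto\varphi(x)]$ denotes the resulting value. Mal'tsev operations are idempotent, so a constant $\varphi$ returns its constant. We say that $\mathsf t$ *consists of* elements of $X_0\subseteq X$ if it lies in the subalgebra generated by $X_0$. Its value then depends only on $\varphi|_{X_0}$.

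Let $\mathcal P$ be a family of sets and let $Z$ be a set. A *section* assigns to each $U\in\mathcal P$ a combination $\mathsf s_U$ of functions $U\to Z$, such that

$$\mathsf s_U[L\mapsto L|_{U'}]=\mathsf s_{U'}\qquad\text{whenever }U'\subseteq U. \tag{6}$$

A section of *level $\kappa$* on a vector space is defined on the subspaces of dimension at most $\kappa$. All vector spaces in this section are finite and over $\mathbb F_2$.

**Theorem 6.1.** *For every $\kappa$ and every finite set $C$ there is a bound $d$ with the following property. For every space $V$ with a colouring $V\to C$, there are a coloured space $Z$ of dimension at most $d$ and a section of level $\kappa$ on $V$ that consists of colour-preserving linear injections into $Z$.*

The point is that $d$ does not depend on $V$. The proof uses Opršal's strong cube terms [22]. The cancellation they produce is related in spirit to Lichter's blurers [17].

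**Lemma 6.2.** *For every $e\ge1$ there is a Mal'tsev term $\mathsf q_e$, with one variable for each non-empty $T\subseteq[e]$, that has the following property. If $(x_T)_{T\subseteq[e]}$ satisfies $x_T=x_{T\cup\{i\}}$ for some $i$ and all $T$, then $\mathsf q_e((x_T)_{T\ne\emptyset})=x_\emptyset$.*

*Proof.* Put $\mathsf q_1=x_{\{1\}}$ and

$$\mathsf q_{e+1}=\mu\bigl(\mathsf q_e((x_T)_T),\ \mathsf q_e((x_{T\cup\{e+1\}})_T),\ x_{\{e+1\}}\bigr).$$

If $i\le e$, the first argument is $x_\emptyset$ and the other two are equal. If $i=e+1$, the first two are equal and the last is $x_\emptyset$. ∎

We first treat sets in place of vector spaces.

**Lemma 6.3.** *For every finite set and every $e$, there is a section on the subsets of size at most $e$ that consists of injections into a set of size $e(e+1)/2$.*

*Proof.* Use induction on $e$, and take $e$ new values $n_1,\dots,n_e$. Let $A=\{a_1,\dots,a_e\}$. For $\emptyset\ne T\subseteq[e]$, obtain $x_T$ from the combination already defined on $A\setminus\{a_i:i\in T\}$ by extending each function with $a_i\mapsto n_i$ for $i\in T$. Put $\mathsf s_A=\mathsf q_e((x_T)_T)$.

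After restriction to $A\setminus\{a_i\}$, the combinations $x_T$ and $x_{T\cup\{i\}}$ coincide, and $x_{\{i\}}$ becomes $\mathsf s_{A\setminus\{a_i\}}$. Lemma 6.2 gives (6). ∎

The next lemma provides sections that are trivial away from one chosen vector.

**Lemma 6.4.** *Suppose that every space has a section of level $\kappa-1$ consisting of linear injections into a fixed space $Z'$. Then there is a space $Y$ with the following property. For every $V$ and every non-zero $w\in V$, there is a section $\mathsf s^w$ of level $\kappa$, made of linear maps into $Y$, such that:*

- *if $w\notin U$, then $\mathsf s^w_U$ is the zero map;*
- *if $w\in U$, then $\mathsf s^w_U$ consists of maps $L$ with $L(w)\ne0$.*

*Proof.* Write $V=\langle w\rangle\oplus V_1$, with coordinate $x$ and projection $\pi$ onto $V_1$. Let $\mathsf r$ be the given section on $V_1$. Let $\Phi$ be the set of linear forms $\varphi$ on $\mathbb F_2\oplus Z'$ with $\varphi(1,0)=1$, and let $Y$ have the basis $(e_\varphi)_{\varphi\in\Phi}$.

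Suppose that $w\in U$. Then $\dim\pi U\le\kappa-1$. For a linear injection $L:\pi U\to Z'$ and $T\subseteq\Phi$ put

$$L_T(u)=\sum_{\varphi\in T}\varphi\bigl(x(u),L\pi u\bigr)\,e_\varphi,\qquad\qquad \mathsf s^w_U=\mathsf r_{\pi U}\bigl[L\mapsto\mathsf q_{|\Phi|}((L_T)_{T\ne\emptyset})\bigr].$$

For $T\neq\emptyset$ we have $L_T(w)=\sum_{\varphi\in T}e_\varphi\ne0$.

If $w\in U'\subseteq U$, then (6) follows from the same property of $\mathsf r$. Suppose instead that $w\notin U'$. The map $u\mapsto(x(u),L\pi u)$ is injective on $U$ and sends $w$ to $(1,0)$. So the image of $U'$ avoids $(1,0)$, and some $\varphi\in\Phi$ vanishes on it. Then $L_T$ and $L_{T\cup\{\varphi\}}$ agree on $U'$ for all $T$. By Lemma 6.2 the inner term restricts to $L_\emptyset=0$. This holds for every $L$, so $\mathsf s^w_U$ restricts to the zero map. ∎

*Proof of Theorem 6.1.* The case $\kappa=0$ is trivial. Suppose that the theorem holds at level $\kappa-1$, so that Lemma 6.4 applies.

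We first describe how to glue the sections $\mathsf s^w$. Let $\mathsf c$ be a section of level $\kappa$ on $V$ consisting of injective functions $\lambda$, not necessarily linear, into a finite set $B$. Enumerate the non-zero vectors of $V$ as $w_1,\dots,w_e$, and put

$$\mathsf t_U=\mathsf c_U\Bigl[\lambda\mapsto\mathsf s^{w_1}_U\bigl[L_1\mapsto\cdots\mathsf s^{w_e}_U[L_e\mapsto(\lambda,L)]\cdots\bigr]\Bigr],\qquad L=\sum_{w_i\in U}e_{\lambda(w_i)}\otimes L_i.$$

Here $L$ is a linear map from $U$ to $\mathbb F_2^B\otimes Y$.

This is a section. To see it, restrict to $U'\subseteq U$ and use (6), from the inside out, to replace each $\mathsf s^{w_i}_U$ by $\mathsf s^{w_i}_{U'}$. The summands with $w_i\notin U'$ vanish. What remains depends only on $\lambda|_{U'}$, so $\mathsf c_U$ can be replaced by $\mathsf c_{U'}$.

The pairs $(\lambda,L)$ of which $\mathsf t_U$ consists have two properties:

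- for $0\ne v\in U$, the component of $L(v)$ with index $\lambda(v)$ is non-zero;
- all components of $L$ with an index outside $\lambda(U)$ are zero.

We apply this construction twice. First take $\mathsf c$ from Lemma 6.3, for sets of size at most $2^\kappa$. By the first property each $L$ is injective. Forgetting $\lambda$, we get a section of linear injections $L_0$ into a space $Z_0$ whose dimension depends only on $\kappa$.

Now let $\chi:V\to C$ be the colouring. Take $B=Z_0\times C$, and obtain $\mathsf c$ from the section just constructed by putting $\lambda(v)=(L_0v,\chi(v))$. Gluing gives a section of linear injections $(L_0,L)$ into $Z=Z_0\oplus(\mathbb F_2^B\otimes Y)$. Give $(z,y)\in Z$ the colour $c$ if $c$ is the unique colour for which the component $y_{(z,c)}$ is non-zero. Give all other vectors the colour $\chi(0)$. By the two properties and the injectivity of $L_0$, each $(L_0,L)$ preserves colours. ∎

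### 6.2. Transferring solutions

Let $d_0$ be $k\rho$ plus the bound of Theorem 6.1 for $\kappa=3k^2\rho$ and $|C|=2^{2^{k\rho}}$. It depends only on $k$.

Call $f:V\to\mathbb F_2$ *rich* if, for every subspace $S$ of dimension less than $d_0$ and every $\chi:S\to\mathbb F_2$, some $v\notin S$ satisfies $f(s+v)=\chi(s)$ for all $s\in S$.

**Corollary 6.5.** *Let $f$ be rich, and let $g:V\to\mathbb F_2$ agree with $f$ on a subspace $S$ of dimension at most $k\rho$. On the subspaces $U\supseteq S$ of dimension at most $3k^2\rho$, there is a section $\mathsf s$ consisting of linear injections $L:U\to V$ that fix $S$ pointwise and satisfy $f\circ L=g|_U$.*

*Proof.* Write $V=S\oplus V_0$, and colour $v\in V_0$ by the function $s\mapsto g(s+v)$. Theorem 6.1 gives a coloured space $Z$, whose colouring we read as a Boolean function on $S\oplus Z$. By richness, there is a linear injection $\iota:S\oplus Z\to V$ that fixes $S$ and pulls $f$ back to this function. Replace each map $L$ in the section by $\iota\circ(\mathrm{id}_S\oplus L)$. ∎

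Each such $L$ extends to an element of $\mathrm{GL}(V)\le\mathcal G$. It therefore maps the elements of $\mathfrak A_g$ supported in $U$ bijectively onto the elements of $\mathfrak A_f$ supported in $LU$. It fixes the elements supported in $S$ and preserves all $\mathcal G$-invariant relations.

**Proposition 6.6.** *Assume that $|\mathrm{GL}_{m-2k\rho}(2)|>k!$. Let $f$ be rich, let $b$ be admissible, and let $\bar a$ lie in both $\mathfrak A_f$ and $\mathfrak A_b$. Let $I$ be invariant. If a quantifier of kind (M) or (F) accepts $I(\mathfrak A_f,\bar a)$, then it accepts $I(\mathfrak A_b,\bar a)$.*

*Proof.* Put $S=\operatorname{supp}\bar a$. By Lemma 4.5(b), we may assume that $\mathfrak A_b=\mathfrak A_g$ with $g|_S=f|_S$. Take $\mathsf s$ from Corollary 6.5.

*Kind (M).* Let $\eta$ be a homomorphism from $I(\mathfrak A_f,\bar a)$ to $\mathfrak T$. For a tagged tuple $x$ in the domain of the interpretation on $\mathfrak A_g$, put

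$$\eta'(x)=\mathsf s_{S+\operatorname{supp}x}[L\mapsto\eta(Lx)].$$

Let $(x_1,\dots,x_s)$ belong to a relation $R$, and let $U=S+\operatorname{supp}(x_1\cdots x_s)$. By (6),

$$(\eta'(x_1),\dots,\eta'(x_s))=\mathsf s_U\bigl[L\mapsto(\eta(Lx_1),\dots,\eta(Lx_s))\bigr].$$

Every tuple on the right lies in $R^{\mathfrak T}$, and hence so does their combination. The same argument, with $\approx$ in place of $R$ and equality in place of $R^{\mathfrak T}$, shows that $\eta'$ is defined on the quotient.

*Kind (F).* Say that a subspace *carries* a fibre if every element of the fibre has a representative supported in that subspace.

*Claim. Let $\mathfrak B$ be $\mathfrak A_f$ or $\mathfrak A_g$, and let $\bar u$ represent an element of a fibre $F$ of $I(\mathfrak B,\bar a)$. Then $F$ is $d$-tame. It is carried by every subspace $U^+\supseteq\operatorname{supp}(\bar a\bar u)$ of dimension $3k\rho$.*

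Put $U=\operatorname{supp}(\bar a\bar u)$, which has dimension at most $2k\rho$. Let $f_0$ agree on $U$ with the function that defines $\mathfrak B$, and let it vanish elsewhere. Then $\bar a\bar u$ lies in $\mathfrak A_{f_0}$, where it determines a fibre $F_0$. By Lemma 4.5(b), some tuple $\bar a\bar u'$ in the same $\mathcal G$-orbit lies in $\mathfrak A_f$, where its fibre is $d$-tame. By Corollary 5.2 and the translation in Section 2, these three fibres are $\mathrm C^k$-equivalent. Hence $F$ and $F_0$ are $d$-tame.

The pointwise stabiliser of $U$ in $\mathrm{GL}(V)$ is $G=\operatorname{Hom}(V/U,U)\rtimes\mathrm{GL}(V/U)$. It preserves $\mathfrak A_{f_0}$ and fixes $\bar a\bar u$, so it acts on $F_0$. The group $G$ is perfect, its first factor is abelian, and its second factor is simple. So every non-trivial quotient of $G$ maps onto $\mathrm{GL}(V/U)$, which has order above $k!$. By tameness, $G$ acts trivially on $F_0$. Since $G$ can move the support of any $\ell$-tuple into $U^+$, this subspace carries $F_0$.

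Now let $\bar w$ represent an element of $F$. The space $U^++\operatorname{supp}\bar w$ has dimension at most $4k\rho\le r$. By Lemma 4.5(b), some $\theta$ that fixes $\bar a\bar u$ and preserves places maps the part of $\mathfrak B$ supported in this space onto the corresponding part of $\mathfrak A_{f_0}$. There $\theta\bar w$ is congruent to a tuple supported in $U^+$. Applying $\theta^{-1}$ proves the claim.

Let $\pi$ be a fibre-preserving permutation of $I(\mathfrak A_f,\bar a)$ that maps $\bar R$ to $\bar R'$. For each fibre $F$ of $I(\mathfrak A_g,\bar a)$ choose a subspace $U_F$ as in the claim. By the claim for both structures, each map $L$ of which $\mathsf s_{U_F}$ consists induces a bijection from $F$ onto a whole fibre of $I(\mathfrak A_f,\bar a)$. Using the operation $xy^{-1}z$ of $\mathrm{Sym}(F)$, put

$$\pi'_F=\mathsf s_{U_F}[L\mapsto L^{-1}\pi L].$$

Take distinct fibres $F_1,\dots,F_s$ with $s\le k$, and let $U=\sum_iU_{F_i}$. Its dimension is at most $3k^2\rho$. Consider the elements of $\prod_i\mathrm{Sym}(F_i)$ that map $\bar R$ to $\bar R'$ on the union of these fibres. This set contains $L^{-1}\pi L$ for every $L$ of which $\mathsf s_U$ consists. It is a coset, so by (6) it contains $(\pi'_{F_1},\dots,\pi'_{F_s})$. All relations have arity at most $k$. Hence the permutations $\pi'_F$ together map $\bar R$ to $\bar R'$. ∎

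## 7. Main Results

**Theorem 7.1.** *For every $k$ there are non-isomorphic finite structures that satisfy the same sentences of $\mathrm{LG}^k$.*

*Proof.* We may assume $k\ge3$. A uniformly random $f$ fails to be rich with probability at most

$$2^{md_0}\cdot2^{2^{d_0}}\cdot\bigl(1-2^{-2^{d_0}}\bigr)^{2^{m-d_0}},$$

since its values on different cosets of a subspace are independent. This tends to zero as $m$ grows. Fix $m>r$ so that it is below $1/2$ and the assumption of Proposition 6.6 holds. Then both values of $\sum_vf(v)$ occur among rich functions. By Lemma 4.3, it suffices to prove the following statement.

*If $f$ and $g$ are rich, and tuples $\bar a$ of $\mathfrak A_f$ and $\bar a'$ of $\mathfrak A_g$ of length at most $k$ lie in the same $\mathcal G$-orbit, then they satisfy the same formulas of $\mathrm{LG}^k$.*

We use induction on formulas. Atomic formulas and connectives are immediate. Counting quantifiers are special cases of (L), as ranks of diagonal matrices over $\mathbb Q$.

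Consider a quantifier applied to an interpretation $I$. By induction, each defining formula agrees, in all $\mathfrak A_f$ with $f$ rich, with one $\mathcal G$-invariant relation. So we may regard $I$ as invariant. Applying an element of $\mathcal G$, we replace $(\mathfrak A_g,\bar a')$ by $(\mathfrak A_b,\bar a)$ with $b$ admissible. By symmetry, it is enough to show that if $I(\mathfrak A_f,\bar a)$ is accepted, then so is $I(\mathfrak A_b,\bar a)$.

For (L), apply Lemma 4.5(a) and Proposition 5.3 with $p=2$. This gives similarity over $\mathbb Z[1/2]$, and hence over $\mathbb Z_{p'}$ for every odd prime $p'$. With $p=q$ we get similarity over $\mathbb Z_2[\zeta_q]$. This ring is free of finite rank over $\mathbb Z_2$, so the Krull–Schmidt theorem gives similarity over $\mathbb Z_2$.

For (G), the generated group is a $p'$-group for $p=2$ or $p=q$, because $d\le k<q$. Apply Lemma 4.5(a) and Proposition 5.4 for this $p$.

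For (F) and (M), apply Proposition 6.6. ∎

**Corollary 7.2.** *There is no $k$ for which $\mathrm{LG}^k$-equivalence coincides with isomorphism of graphs.*

*Proof.* Our structures have only unary and binary relations. The usual encoding of such a structure as a graph without isolated vertices attaches a fixed gadget to each element and each related pair. It is a quantifier-free tagged interpretation of dimension 2, and it reflects isomorphism. A sentence of $\mathrm{LG}^k$ about the graph translates into $\mathrm{LG}^{2k}$, by replacing each variable with two and distinguishing cases on the tags. Apply Theorem 7.1 to $2k$. ∎

**Corollary 7.3.** *Some polynomial-time decidable class of graphs is not definable in $\mathrm{LG}^k$ for any $k$.*

*Proof.* Take the graphs that consist of the encoding of some $\mathfrak A_f$ with $\sum_vf(v)=0$, for any values of $k$ and $m$, together with at least $2^{\nu^2}$ isolated vertices. Here $\nu$ is the number of vertices of the encoding. Exhaustive search over the parameters, the function $f$ and all bijections decides this class in polynomial time. Isolated vertices can be supplied by additional tags. So the pairs of Corollary 7.2 remain equivalent after padding, and exactly one graph of each pair lies in the class. ∎

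**Corollary 7.4.** *No extension of FPC by operators of the kinds (L), (G), (F) and (M) captures PTIME. In particular, rank logic does not capture PTIME when it is extended by solvability of linear systems over $\mathbb Z$ and by Luks's algorithm for all the classes $\Gamma_d$ and for groups of odd order.*

*Proof.* For each input size, unfold the fixed points and replace number variables by tags and case distinctions, as for FPC [23] and rank logic [13, 15]. Numerical outputs are expressed by thresholds. The number of element variables and the values of $d$ are bounded in terms of the sentence alone. So the sentence is equivalent to one of some $\mathrm{LG}^k$, and Corollary 7.3 applies. ∎

The result has three limits. First, our structures grow like a tower of exponentials in $k$, so they give no useful bound on the number of variables needed for $n$-vertex graphs. Second, we have not treated choiceless polynomial time with these operators. Third, Proposition 5.4 does not cover a generated group whose order is divisible by both 2 and $q$. It remains open whether FPC with string isomorphism for *all* solvable groups given by generators captures PTIME.
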